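\documentclass[12pt]{amsart}
\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newtheorem{example}{Example}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\fP}{\mathfrak{P}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fr}{\mathfrak{r}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\SO}{\operatorname{SO}}
\newcommand{\Cl}{\operatorname{Cl}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\ord}{\operatorname{ord}}
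\newcommand{\tr}{\operatorname{tr}}
\newcommand{\disc}{\operatorname{disc}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\vol}{\operatorname{vol}}

\begin{document}
\title{Prescribed $p$-class groups of totally real $S_n$-fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $p$ be an odd prime and let $A$ be a finite abelian $p$-group. We prove that for every $n\geq 2$ with $nA=0$, infinitely many totally real fields of degree $n$ with Galois group $S_n$ have $p$-class group isomorphic to $A$. As a corollary, every $p$-rank occurs infinitely often when $p\mid n$. The proof starts from a tower of fields and changes one completion at a time, by means of a modular form whose coefficients are sums of Dedekind zeta values.
\end{abstract}
\maketitle

\section{Introduction}\label{section_intro}
Let $p$ be an odd prime, and let $\Cl_p(K)$ be the $p$-part of the class group of a number field $K$. Genus theory bounds this group from below (see \cite{Ishida}). Suppose that $K$ has no abelian subfield other than $\Q$, that $r_1,\ldots,r_g$ are distinct primes with $r_i\equiv 1\pmod{p^{a_i}}$, and that $p^{a_i}$ divides every ramification index of $K$ above $r_i$. Then there is a surjection
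\begin{equation}\label{equation_genus}
\Cl_p(K)\longrightarrow \Z/p^{a_1}\oplus\cdots\oplus\Z/p^{a_g}.
\end{equation}

To prescribe $\Cl_p(K)$ exactly one also needs an upper bound, and this usually comes from the action of a $p$-group of automorphisms. In this way Gerth \cite{Gerth1} realized every elementary abelian $p$-group as a $p$-class group, Yahagi \cite{Yahagi} realized every finite abelian $p$-group, and Ozaki \cite{Ozaki} realized every finite $p$-group as the group of a $p$-class field tower. For finer results on $p$-extensions see \cite{KP,Liu}. Non-Galois cubic fields can be treated at $p=3$ through their quadratic resolvents \cite{Gerth2}.

By an \emph{$S_n$-field} we mean a field of degree $n$ whose Galois closure has group $S_n$. For $n\geq5$ this group has no nontrivial normal $p$-subgroup, and the methods above do not apply. Some exact results at the prime $2$ come from the geometry of numbers. Ho, Shankar and Varma \cite{HSV} found infinitely many fields of each odd degree with odd class number, and Bhargava, Shankar, Siad and Swaminathan \cite{BSSS} found infinitely many cubic fields whose class group has $2$-rank one. For odd $p$ and $n\geq 5$, we know of no nontrivial group that has been shown to be the $p$-class group of infinitely many $S_n$-fields. Our goal is to show that every group on the right of \eqref{equation_genus} has this property.

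To state the result we need some notation. Let $\Q_\infty$ be the cyclotomic $\Z_p$-extension of $\Q$. For a totally real field $K$, let $M_K$ be its maximal abelian pro-$p$ extension unramified outside $p$, and put
\[
K_\infty:=K\Q_\infty,\qquad \cT_K:=\Gal(M_K/K_\infty).
\]
The group $\cT_K$ is finite exactly when Leopoldt's conjecture holds for $K$ and $p$. Our main result is as follows.

\begin{theorem}\label{theorem_main}
Let $p$ be an odd prime, let $n\geq2$, and let $A$ be a finite abelian $p$-group with $nA=0$. There are infinitely many totally real $S_n$-fields $K$ such that
\[
\Cl_p(K)\cong\cT_K\cong A,
\]
and such that the Hilbert $p$-class field of $K$ is the compositum of $K$ with an abelian extension of $\Q$.
\end{theorem}

Taking $A$ elementary abelian gives the following.

\begin{corollary}\label{coro_rank}
Let $p$ be an odd prime dividing $n$. For every $g\geq0$, infinitely many totally real $S_n$-fields have a class group of $p$-rank exactly $g$.
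\end{corollary}

\begin{example}
Infinitely many totally real $S_5$-fields have class number divisible by $5$ but not by $25$. Infinitely many totally real $S_9$-fields have $3$-class group $\Z/9\oplus\Z/3$. Every finite abelian $p$-group is the $p$-class group of infinitely many fields whose only proper subfield is $\Q$.
\end{example}

The group $\cT_K$ controls the valuations of certain zeta values. Write $\ord$ for a fixed extension to $\overline{\Q}\subset\mathbb{C}$ of the $p$-adic valuation, with $\ord p=1$.

\begin{corollary}\label{coro_zeta}
Let $p$ be an odd prime dividing $n$, and let $g\geq 0$. Infinitely many totally real $S_n$-fields $K$ satisfy
\[
\ord\frac{\zeta_K(1-k)}{\zeta(1-k)}=g\quad\text{for every positive multiple $k$ of }(p-1)p^g.
\]
\end{corollary}

\begin{remark}
The condition $nA=0$ is forced by the last assertion of Theorem \ref{theorem_main}. Indeed, if $H/\Q$ is an abelian $p$-extension and $KH/K$ is unramified, then $\Gal(H/\Q)$ is generated by inertia groups whose orders divide $n$. We prove nothing about groups of larger exponent, or about $p=2$.
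\end{remark}

For real quadratic fields and $A=0$, results of this kind were obtained by Ono \cite{Ono} and Byeon \cite{Byeon} from the Eisenstein series of Cohen \cite{Cohen}. We use an analogue of Cohen's series in degree $n$, obtained from a Lie algebra version of the integral of Jacquet and Zagier \cite{JZ}. Comparing its expansions at two cusps lets us change the completion of a field at one prime. Finitely many other completions are kept, and the increase in $\ord\zeta_K(1-k)$ is bounded by a local quantity.

When $A\neq0$ we can afford no increase at all, and two further ingredients are needed. The first is a tower of fields whose top member has $\cT_K\cong A$, with all of $A$ explained by genus theory over $\Q$, and is totally ramified at one extra prime. The second is a local computation showing that this prime can be broken up with no increase. Breaking it up enlarges the Galois group to $S_n$.

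Section \ref{section_orbital} introduces the orbital integrals that produce zeta values, and Section \ref{section_gaussian} constructs the test function at the real place. In Section \ref{section_modular} we build the modular form and prove the theorem on changing a completion. The local computations are in Section \ref{section_local}. Section \ref{section_proof} contains the construction of the tower and the proofs of the results above.

\section{Orbital Integrals}\label{section_orbital}
In Sections \ref{section_orbital}--\ref{section_local} we fix $n\geq2$ and an even integer $k>n$, and we put $d:=n(n-1)/2$. Let $\cW$ be the space of pairs $x=(X,u)$, where $X$ is an $n\times n$ matrix and $u$ is a column vector. The group $G=\GL_n$ acts by $g\cdot(X,u)=(gXg^{-1},gu)$. Put
\[
\Delta(X,u):=\det(u,Xu,\ldots,X^{n-1}u),
\]
and call $x$ \emph{cyclic} if $\Delta(x)\neq0$. We have $\Delta(g\cdot x)=\det g\cdot\Delta(x)$.

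The letter $f$ denotes a monic polynomial of degree $n$, identified with its vector of coefficients, and $f_X$ is the characteristic polynomial of $X$. Over a field $F$, let $E_f:=F[T]/(f)$ and let $\alpha\in E_f$ be the class of $T$. Let $X_f$ be the matrix of $\alpha$ in the basis $1,\alpha,\ldots,\alpha^{n-1}$, and put $x_f:=(X_f,e_1)$. The map $(g,f)\mapsto g\cdot x_f$ is an isomorphism onto the variety of cyclic pairs, with inverse
\begin{equation}\label{equation_inverse}
g=(u,Xu,\ldots,X^{n-1}u),\qquad f=f_X .
\end{equation}
Over a local field, the Haar measures are related by
\begin{equation}\label{equation_measure}
dx=\kappa\,|\det g|\,dg\,df
\end{equation}
for a constant $\kappa>0$. Indeed, $dx/|\Delta(x)|$ is $G$-invariant, and at $g=1$ the Jacobian is a polynomial in $f$ with no zeros over the algebraic closure.

For a Schwartz function $\varphi$ on $\cW(F)$, with $F=\R$ or $\Q_\ell$, define
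\[
O(f,\varphi,s):=\int_{G(F)}\varphi(g\cdot x_f)|\det g|^s\,dg,\qquad O(f,\varphi):=O(f,\varphi,k),
\]
where $G(\Z_\ell)$ has volume one. By \eqref{equation_inverse}, both $g$ and $f$ are polynomials in $g\cdot x_f$. Over $\R$, it follows that $O(f,|\varphi|)$ is finite and rapidly decreasing in $f$, and that $O(f,\varphi)$ is continuous. Over the finite adeles, it follows that the integral vanishes for $f$ outside a compact set and is bounded by a constant multiple of $\zeta(k)\zeta(k-1)\cdots\zeta(k-n+1)$. These bounds justify the unfolding in Section \ref{section_modular}.

Let $F=\Q_\ell$ and $R_f:=\Z_\ell+\Z_\ell\alpha+\cdots+\Z_\ell\alpha^{n-1}$. The cosets $G(\Z_\ell)g$ correspond to the lattices $L=g^{-1}\Z_\ell^n$ in $E_f$, and $|\det g|=[L:R_f]^{-1}$ in terms of the generalized index. For separable $f$ we put
\[
N(f,\varphi):=O(f,\varphi)/\zeta_{E_f}(k),
\]
where $\zeta_E(s)=\prod(1-\ell^{-n_is})^{-1}$ and the $n_i$ are the residue degrees of the factors of $E$. Two kinds of test functions will be used repeatedly.

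First, for a compact open set $U$ of polynomials, let $\varphi_U$ be the characteristic function of $\{g\cdot x_f: g\in G(\Z_\ell),\,f\in U\}$. Then
\begin{equation}\label{equation_phiU}
O(f,\varphi_U,s)=\mathbf{1}_U(f).
\end{equation}
Second, let $\varphi^0_\ell$ be the characteristic function of $\cW(\Z_\ell)$. Its orbital integral vanishes unless $f\in\Z_\ell[T]$, and then it counts the $R_f$-lattices containing $R_f$. These are dual to the $R_f$-lattices inside the dual of $R_f$, which were counted by Yun.

\begin{proposition}[{\cite[Theorem 2.5]{Yun}}]\label{prop_yun}
For separable $f\in\Z_\ell[T]$ we have $O(f,\varphi_\ell^0,s)=\zeta_{E_f}(s)P_f(\ell^{-s})$, where $P_f$ is a polynomial with integer coefficients. If $R_f$ is the maximal order, then $P_f=1$.
\end{proposition}

\section{A Gaussian Test Function}\label{section_gaussian}
In this section $F=\R$. If $f$ has roots $\lambda_1,\ldots,\lambda_n$, put $Q(f):=\frac12\sum\lambda_i^2$. For separable $f$ define
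\[
W(f):=\begin{cases}\disc(f)^{k-1/2}e^{-2\pi Q(f)}&\text{if all roots of $f$ are real},\\ 0&\text{otherwise}.\end{cases}
\]
Write $|X|^2=\tr XX^t$, and let $\mathcal{P}$ be the space of polynomial multiples of $e^{-\pi|X|^2-\pi|u|^2}$. We use a Thom form to find a function in $\mathcal{P}$ with orbital integral $W$. This follows the ideas of Kudla and Millson \cite{KM}. Mihatsch, Sankaran and Yang \cite{MSY} constructed Gaussians for the Jacquet--Rallis trace formula in the same way. The form $\eta$ below plays the role of an Eisenstein class, as in \cite{BCG}.

\begin{lemma}\label{lemma_thom}
There is $\varphi\in\mathcal{P}$ with $O(f,\varphi)=W(f)$ for all separable $f$.
\end{lemma}
\begin{proof}
Let $G^+$ be the identity component of $G(\R)$ and let $D=\SO(n)\backslash G^+$. This is a complete Riemannian manifold of dimension $d+n$. Write $dg\,g^{-1}=\theta^++\theta^-$, with $\theta^+$ symmetric and $\theta^-$ skew. The adjoint action of $\SO(n)$ on skew matrices defines an oriented Euclidean bundle of rank $d$ on $D$. It has the metric connection $\nabla y=dy-[\theta^-,y]$, whose curvature is a constant multiple of $[\theta^+,\theta^+]$.

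Mathai and Quillen \cite{MQ} construct a closed $d$-form $\Omega$ on the total space of such a bundle, with integral one on each fibre. In an oriented orthonormal frame it is $e^{-2\pi|y|^2}$ times a universal polynomial in $\nabla y$ and the curvature.

Fix a cyclic pair $x=(X,u)$ with $f_X$ separable. Write $gXg^{-1}=Y=Y^++Y^-$, again with $Y^+$ symmetric and $Y^-$ skew. Then $\sigma=Y^-$ is a section of the bundle, and
\begin{equation}\label{equation_majorant}
\nabla\sigma=[\theta^+,Y^+],\qquad |Y|^2=\tr X^2+2|Y^-|^2 .
\end{equation}
Let $\eta$ be the pullback, under the map $g\mapsto z=g^tgu$, of the form
\[
e^{-\pi z^tu}\Delta(X^t,z)^{k-1}dz_1\wedge\cdots\wedge dz_n
\]
of top degree on $\R^n$. Thus $\eta$ is a closed $n$-form on $D$, and
\[
\eta=(\det g)^ke^{-\pi|gu|^2}\Delta(Y^t,gu)^{k-1}\bigwedge_{i}(2\theta^+gu)_i .
\]
For $t>0$ put $I_t(x):=\int_D(t\sigma)^*\Omega\wedge\eta$. By \eqref{equation_majorant} there is $\varphi\in\mathcal{P}$, independent of $x$, with
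\begin{equation}\label{equation_I}
e^{-\pi\tr X^2}I_1(x)=\int_{G^+}\varphi(g\cdot x)(\det g)^k\,dg .
\end{equation}

The integral $I_t(x)$ does not depend on $t$. Indeed, $\partial_t(t\sigma)^*\Omega=d\beta_t$, where $t\beta_t$ is the pullback by $t\sigma$ of the contraction of $\Omega$ with the radial vector field. Both $\beta_t\wedge\eta$ and its differential are bounded by $(\det g)^k$ times a rapidly decreasing function of $g\cdot x$, locally uniformly in $t$. Hence both are integrable. By Stokes' theorem for complete manifolds \cite{Gaffney}, the differential has integral zero. We may therefore let $t\to\infty$.

Schur's inequality $\sum|\lambda_i|^2\leq|Y|^2$ and \eqref{equation_majorant} give $|Y^-|^2\geq\sum(\operatorname{Im}\lambda_i)^2$. If some eigenvalue is not real, then $I_t(x)\ll t^de^{-ct^2}$ for $t\geq 1$ with some $c>0$, and so $I_1(x)=0$.

Suppose that the eigenvalues are real. Since $I_1(x)\Delta(x)^k$ is $G^+$-invariant, we may assume that $X=\diag(\lambda_1,\ldots,\lambda_n)$ with $\lambda_1<\cdots<\lambda_n$. Then $\Delta(x)=\delta\prod u_i$, where $\delta=\prod_{i<j}(\lambda_j-\lambda_i)$. Represent the points of $D$ by $g=\nu a$, with $\nu$ upper unipotent and $a$ positive diagonal. The map $\nu\mapsto Y^-$ is a polynomial bijection with polynomial inverse. We may thus use $y=tY^-$ and $a$ as coordinates.

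In terms of $dy$ and $da_i/a_i$, the integrand is bounded for all $t\geq1$ by a fixed polynomial in $|y|$ and $|au|$ times
\[
(\det a)^k\exp\left(-2\pi|y|^2-\frac{|au|^2}{C(1+|y|)^C}\right),
\]
for a constant $C$. This is integrable because no $u_i$ vanishes. As $t\to\infty$, we have $\nu\to1$, and both $\theta^-$ and the curvature tend to zero. So $(t\sigma)^*\Omega$ tends to the Gaussian form in $y$ of mass one, and dominated convergence gives
\[
I_1(x)=\pm\delta^{k-1}\prod_{i}\int_0^\infty e^{-\pi hu_i^2}u_i^kh^{k-1}dh
=\pm\left(\frac{(k-1)!}{\pi^k}\right)^n\frac{\delta^{2k-1}}{\Delta(x)^k}.
\]
The sign comes from the orientation of the coordinates and does not depend on $u$. It is therefore the same on the two $G^+$-orbits of cyclic pairs above $f_X$. By continuity it is constant on the connected set of separable polynomials with real roots. As $k$ is even, the two components of $G(\R)$ contribute equally to $O(f,\varphi)$. By \eqref{equation_I}, $O(f,\varphi)$ is a nonzero constant multiple of $W(f)$.
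\end{proof}

Next we fix the weight. Put
\[
\square:=\sum_{i,j}\frac{\partial^2}{\partial X_{ij}\partial X_{ji}},\qquad \mathcal{H}:=\pi\tr X^2-\frac{\square}{4\pi},\qquad w:=\frac n2+kd .
\]

\begin{proposition}\label{prop_gaussian}
There is $\varphi_\infty\in\mathcal{P}$ with $\mathcal{H}\varphi_\infty=w\varphi_\infty$ and $O(f,\varphi_\infty)=W(f)$ for all separable $f$.
\end{proposition}
\begin{proof}
Let $\xi$ be a smooth function with compact support in the separable polynomials. We claim that
\begin{equation}\label{equation_radial}
\square\left(|\Delta|^{k-1}\xi(f_X)\right)=|\Delta|^{k-1}(\mathcal{L}\xi)(f_X),\qquad
\mathcal{L}:=\sum_i\frac{\partial^2}{\partial\lambda_i^2}+\sum_{i\neq j}\frac{2k}{\lambda_i-\lambda_j}\frac{\partial}{\partial\lambda_i}.
\end{equation}
Here $\mathcal{L}$ is the Calogero--Moser operator, viewed as a differential operator in the coefficients of $f$. A polynomial on $\cW$ that transforms by $\det^{k-1}$ is $\Delta^{k-1}$ times a polynomial in $f_X$. Since $\square$ commutes with $G$ and lowers the degree in $X$, we get $\square\Delta^{k-1}=0$.

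For the form $\tr(XX')$, the gradient of $\lambda_i$ is the corresponding spectral projector. Moving $X$ in this direction changes only $\lambda_i$. Together with the second order perturbation formula for an eigenvalue, this gives
\[
\langle\nabla\lambda_i,\nabla\lambda_j\rangle=\delta_{ij},\qquad
\langle\nabla\Delta,\nabla\lambda_i\rangle=\sum_{j\neq i}\frac{\Delta}{\lambda_i-\lambda_j},\qquad
\square\lambda_i=\sum_{j\neq i}\frac{2}{\lambda_i-\lambda_j},
\]
and \eqref{equation_radial} follows. It holds across $\Delta=0$, since $k\geq4$ makes $|\Delta|^{k-1}$ twice continuously differentiable.

By \eqref{equation_measure}, for $\varphi\in\mathcal{P}$ we have
\[
\int\varphi(x)|\Delta(x)|^{k-1}\xi(f_X)\,dx=\kappa\int O(f,\varphi)\xi(f)\,df .
\]
On polynomials with real roots, $\mathcal{L}$ is symmetric for the measure $\disc(f)^{k-1/2}df=\delta^{2k}d\lambda$. A direct computation gives
\[
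\left(2\pi Q-\frac{\mathcal{L}}{4\pi}\right)e^{-2\pi Q}=we^{-2\pi Q}.
\]
Integration by parts now shows that $O(\cdot,\varphi)=cW$ implies $O(\cdot,\mathcal{H}\varphi)=wcW$.

The space $\mathcal{P}$ is spanned by eigenfunctions of $\mathcal{H}$, namely by products of Hermite functions. Hence the $w$-component of the function $\varphi$ of Lemma \ref{lemma_thom} is $P(\mathcal{H})\varphi$ for a polynomial $P$ with $P(w)=1$. This component has the required properties.
\end{proof}

\section{Modular Forms and Change of Completion}\label{section_modular}
Let $q>n$ be a prime different from $p$, and let $\psi$ be a nontrivial additive character of $\Q_q$. For a Schwartz function on $\cW(\Q_q)$ define
\[
\widehat\varphi(Y,u):=\int\varphi(X,u)\psi(\tr XY)\,dX,
\]
with the self-dual measure. This partial Fourier transform commutes with $G(\Q_q)$.

Let $E$ and $E'$ be \'etale $\Q_q$-algebras of degree $n$. We write
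\[
E\xrightarrow{\ c\ }E'
\]
if there is a Schwartz function $\varphi$ with the following properties, in which the values of $N$ are required to lie in one cyclotomic field.
\begin{enumerate}[\rm (i)]
\item For separable $f$, we have $N(f,\varphi)=0$ unless $E_f\cong E'$, and always $\ord N(f,\varphi)\geq0$.
\item On a nonempty open set of polynomials $f$ with $E_f\cong E$, we have $\ord N(f,\widehat\varphi)\leq c$.
\end{enumerate}
This does not depend on $\psi$. Rescaling $Y$ rescales the roots of $f$, and it multiplies the orbital integrals and the self-dual measure by powers of $\sqrt q$.

\begin{theorem}\label{theorem_change}
Let $K$ be a product of totally real fields, of total degree $n$, and let $S$ be a finite set of primes with $q\notin S$. Suppose that $K\otimes\Q_q\xrightarrow{c}E'$. Then there is a product $K'$ of totally real fields with
\[
K'\otimes\Q_q\cong E',\qquad K'\otimes\Q_\ell\cong K\otimes\Q_\ell\quad(\ell\in S),
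\]
and
\[
\ord\zeta_{K'}(1-k)\leq\ord\zeta_K(1-k)+c .
\]
\end{theorem}

We use the following $q$-expansion principle, which Radu \cite{Radu} applied in a similar way to the partition function.

\begin{proposition}[{\cite[VII, Corollaries 3.12 and 3.13]{DRap}}]\label{prop_qexp}
Let $\Phi$ be a holomorphic modular form of integral weight on $\Gamma(N)$ with coefficients in $\Q(\mu_N)$. Let $\gamma\in\SL_2(\Z)$ have lower left entry divisible by the $p$-part of $N$. Then $\Phi|\gamma$ has coefficients in $\Q(\mu_N)$, and the minimum of $\ord$ on the coefficients exists and is the same for $\Phi$ and $\Phi|\gamma$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{theorem_change}]
Let $\varphi_q$ satisfy (i) and (ii). Since $\cO_K[1/q]$ is dense in $K\otimes\Q_q$, it contains an element whose characteristic polynomial $f_0$ lies in the open set of (ii). Thus $K\cong\Q[T]/(f_0)$.

Let $M$ be a positive integer prime to $q$, divisible by $2p$, by the primes in $S$, and by all primes $\ell\neq q$ dividing $\disc f_0$. For $\ell\mid M$ let $U_\ell$ be the set of $f\in\Z_\ell[T]$ congruent to $f_0$ modulo $M$, and put $\varphi_\ell=\varphi_{U_\ell}$. For $\ell\nmid Mq$ put $\varphi_\ell=\varphi_\ell^0$. For separable $f\in\Q[T]$ with real roots, define
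\[
a(f):=\left(\frac{2(k-1)!}{(2\pi)^k}\right)^n\disc(f)^{k-1/2}\prod_\ell O(f,\varphi_\ell),\qquad
\Theta(\tau):=\sum_fa(f)e^{2\pi iQ(f)\tau}.
\]
Define $\widehat a(f)$ and $\widehat\Theta$ in the same way, with $\widehat\varphi_q$ in place of $\varphi_q$.

After replacing $M$ by a large power, we may assume two things. First, by Krasner's lemma, for $\ell\mid M$ every $f\in U_\ell$ has $E_f\cong K\otimes\Q_\ell$, and $\disc f/\disc f_0$ is an $\ell$-adic unit. Second, $f_0$ is the only $f$ with $\widehat a(f)\neq0$ and $Q(f)=Q(f_0)$. Indeed, such $f$ have bounded coefficients and bounded denominators, independently of $M$, and they are congruent to $f_0$ modulo $M$.

Put $\vartheta(\tau)=\sum_{m\in\Z}e^{\pi im^2\tau}$. We show that $\Theta\vartheta^n$ is a modular form of weight $w+n/2=n+kd$. Our use of the Weil representation on a space of matrices is similar to that in \cite{Zhang}. For $\tau$ with imaginary part $y>0$, put
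\[
\varphi_\tau(X,u):=y^{n^2/4-w/2}e^{\pi i\operatorname{Re}(\tau)\tr X^2}\varphi_\infty(\sqrt yX,u).
\]
Since $\Delta$ has degree $d$ in $X$, Proposition \ref{prop_gaussian} shows that $O(f,\varphi_\tau)$ equals $\disc(f)^{k-1/2}e^{2\pi iQ(f)\tau}$ for separable $f$ with real roots, and vanishes for the other separable $f$. The function $\varphi_p$ is supported on cyclic pairs with separable characteristic polynomial, and $G(\Q)$ acts freely on these. Unfolding shows that $\Theta(\tau)$ is a nonzero constant multiple of the absolutely convergent integral
\begin{equation}\label{equation_theta}
\int_{G(\mathbb{A})/G(\Q)}\ \sum_{x\in\cW(\Q)}\Big(\varphi_\tau\otimes\bigotimes_\ell\varphi_\ell\Big)(g\cdot x)\,|\det g|^k\,dg .
\end{equation}
The same holds for $\widehat\Theta$, with the same constant.

Fix $g$ and $u$ in \eqref{equation_theta}. The sum over $X$, multiplied by $\vartheta^n$, is a theta series for the quadratic form $\frac12\tr X^2+\frac12|z|^2$ on $M_n(\Q)\oplus\Q^n$. This space has even dimension, so its Weil representation \cite{Weil} is a representation of $\SL_2(\mathbb{A})$. It commutes with conjugation by $g$, which is an orthogonal transformation. The equation $\mathcal{H}\varphi_\infty=w\varphi_\infty$ says that the real component has weight $w+n/2$.

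The finite components are fixed by a principal congruence subgroup of some level $N$, independent of $g$ and $u$. Hence $\Theta\vartheta^n$ transforms with weight $n+kd$ under $\Gamma(N)$. Its coefficients have polynomial growth, so it is holomorphic at all cusps. We enlarge $N$ so that $\Q(\mu_N)$ contains the values in (i) and (ii).

Choose $\gamma\in\SL_2(\Z)$ congruent to $\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)$ modulo the $q$-part of $N$, and to the identity modulo the rest of $N$. It acts at $q$ by a root of unity times the Fourier transform, and it fixes the other finite components. Since $\Z_q^n$ is self-dual, for a suitable $\psi$ we obtain
\[
(\Theta\vartheta^n)|\gamma=\epsilon\,\widehat\Theta\vartheta^n
\]
with a root of unity $\epsilon$.

It remains to compare the coefficients. Write $K_f=\Q[T]/(f)$ and $\disc f=i(f)^2\disc K_f$, with $i(f)\in\Q_{>0}$. The functional equation of $\zeta_{K_f}$ gives
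\[
a(f)=\pm\zeta_{K_f}(1-k)\,i(f)^{2k-1}\prod_\ell N(f,\varphi_\ell),
\]
and similarly for $\widehat a(f)$. In particular $a(f)\in\Q(\mu_N)$. By \eqref{equation_phiU} and the choice of $M$, the valuation $b$ of $i(f)^{2k-1}\prod_{\ell\mid M}N(f,\varphi_\ell)$ is the same for all $f$ that occur in either series. By Proposition \ref{prop_yun}, the factors with $\ell\nmid Mq$ are $p$-integral, and they equal $1$ for $f=f_0$. Therefore
\[
\ord a(f)\geq b+\ord\zeta_{K_f}(1-k),\qquad \ord\widehat a(f_0)\leq b+\ord\zeta_K(1-k)+c .
\]
Now $\widehat a(f_0)$ is a coefficient of $\widehat\Theta$, and $\vartheta$ is an invertible power series over $\Z$. By Proposition \ref{prop_qexp}, some $f$ has $\ord a(f)\leq\ord\widehat a(f_0)$. We take $K'=K_f$.
\end{proof}

\section{Local Fourier Transforms}\label{section_local}
We keep the prime $q>n$, $q\neq p$. The purpose of this section is to prove the following.

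\begin{proposition}\label{prop_links}
Let $E_n$ and $E_{n-1}$ be any totally ramified extensions of $\Q_q$ of degrees $n$ and $n-1$.
\begin{enumerate}[\rm (1)]
\item We have $E_{n-1}\times\Q_q\xrightarrow{c}E_n$ with $c=\ord\left((q^k-1)(q^{k-1}-1)\right)$.
\item We have $E_n\xrightarrow{0}E_{n-1}\times\Q_q$.
\item If $q\equiv1\pmod p$, $p\nmid n$, and $E$ is the unramified field of degree $n$, then $E\xrightarrow{0}E_n$.
\item If $k>n+1$ and $E\xrightarrow{c}E'$ in degree $n$, then $E\times\Q_q\xrightarrow{c}E'\times\Q_q$.
\end{enumerate}
\end{proposition}

For the first three parts we take $\psi$ of conductor $q\Z_q$. We write $\doteq$ for equality up to a sign and a power of $\sqrt q$. Our test functions are Lie algebra versions of those attached to simple supercuspidal representations \cite{GR}.

A \emph{chain} is a decreasing sequence of lattices $(L_i)_{i\in\Z}$ with $[L_i:L_{i+1}]=q$ and $L_{i+n}=qL_i$. Fix a chain $(\Lambda_i)$ with $\Lambda_0=\Z_q^n$. Let $I\subset G(\Z_q)$ be its stabilizer, and let
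\[
\fP^m:=\{X: X\Lambda_i\subset\Lambda_{i+m}\text{ for all }i\}.
\]
The dual of $\fP^m$ is $\fP^{1-m}$. Choose bases of the lines $\Lambda_i/\Lambda_{i+1}$ compatible with multiplication by $q$. Then $X\in\fP^m$ acts on the graded pieces by scalars $x_1,\ldots,x_n\in\F_q$.

For $\varepsilon=\pm1$ and $\beta\in\F_q^\times$, let $\varphi_{\varepsilon,\beta}$ be $\vol(I)^{-1}$ times the characteristic function of the set
\[
X\in\fP^{\varepsilon},\qquad x_1\cdots x_n=\beta,\qquad u\in\Lambda_0\setminus\Lambda_1 .
\]
Its transform is supported on $Y\in\fP^{-\varepsilon}$ and $u\in\Lambda_0\setminus\Lambda_1$. Number the scalars $y_i$ of $Y$ so that $\tr XY\equiv\sum x_iy_i$. If exactly $\nu\geq1$ of them vanish, then
\begin{equation}\label{equation_kloosterman}
\vol(I)\,\widehat\varphi_{\varepsilon,\beta}(Y,u)\doteq\sum_{x_1\cdots x_n=\beta}\psi\Big(\sum x_iy_i\Big)=(-1)^{n-\nu}(q-1)^{\nu-1},
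\end{equation}
and the omitted factor is independent of $(Y,u)$. The orbital integrals of both functions are sums over chains in $E_f$. Each chain is numbered so that $1\in L_0\setminus L_1$, and it is counted with the factor $[L_0:R_f]^{-s}$.

For $\varphi_{\varepsilon,\beta}$ itself, a chain contributes only if $\alpha L_i=L_{i+\varepsilon}$ for all $i$. Then $E_f$ is a totally ramified field with uniformizer $\alpha^\varepsilon$, and the chain consists of its fractional ideals. Hence
\begin{equation}\label{equation_elliptic}
O(f,\varphi_{\varepsilon,\beta},s)=q^{ms}\mathbf{1}_{U_{\varepsilon,\beta}}(f)
\end{equation}
for an integer $m$ independent of $f$. Here $U_{1,\beta}$ consists of the Eisenstein polynomials with $f(0)\equiv-\beta q\pmod{q^2}$, and $U_{-1,\beta}$ consists of the $f$ congruent to $T^n-\beta/q$ modulo $\Z_q[T]$. Since $q>n$, on $U_{\varepsilon,\beta}$ we have $E_f\cong\Q_q((\beta q^\varepsilon)^{1/n})$. For either sign we can choose $\beta$ so that this field is $E_n$, and we do so.

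\begin{lemma}\label{lemma_chains}
Let $\varpi$ be a uniformizer of $E_{n-1}$, let $z\in q^2\Z_q$, and let $f$ be the characteristic polynomial of $\alpha=(\varpi,z)\in E_{n-1}\times\Q_q$. For $\operatorname{Re}s>0$ the orbital integral below converges absolutely, and
\[
O(f,\widehat\varphi_{-1,\beta},s)\doteq1-q^{1-s},
\]
where the omitted factor is independent of $f$ and $s$.
\end{lemma}
\begin{proof}
Put $M_{i,j}=\varpi^i\cO_{E_{n-1}}\times q^j\Z_q$. The order $R_f$ consists of the pairs in $M_{0,0}$ whose two entries have the same residue in $\F_q$. Its maximal ideal is $M_{1,1}$. It follows that the $R_f$-lattices are the $M_{i,j}$ and the lattices
\[
N_{i,j,e}=\Z_q(\varpi^i,eq^j)+M_{i+1,j+1},\qquad e\in\F_q^\times .
\]
We have $R_f=N_{0,0,1}$ and $[M_{i,j}:R_f]=q^{1-i-j}$.

The chains with $\alpha L_i\subset L_{i+1}$ are exactly the chains of $R_f$-lattices. They are made of left steps $M_{i,j}\supset M_{i+1,j}$, right steps $M_{i,j}\supset M_{i,j+1}$, and double steps $M_{i,j}\supset N_{i,j,e}\supset M_{i+1,j+1}$. Since $qM_{i,j}=M_{i+n-1,j+1}$, there are two kinds of period. We give their weights from \eqref{equation_kloosterman}, omitting $(-1)^n$.
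\begin{itemize}
\item There are $n-1$ left steps and one right step. The maps induced by $\alpha$ into and out of the right step vanish, and the others do not. So $\nu=2$ and the weight is $q-1$.
\item There are $n-2$ left steps and one double step. Only the map between the two halves of the double step vanishes. So $\nu=1$ and the weight is $-1$.
\end{itemize}
A given left step lies in $n-1$ chains of the first kind and $(n-2)(q-1)$ of the second, so its total weight is $q-1$. Any other step lies in a single chain. Put $t=q^{-s}$ and sort the chains by the step $L_0\supset L_1$:
\[
\renewcommand{\arraystretch}{1.3}
\begin{array}{l|l|l}
L_0\supset L_1&\text{condition for }1\in L_0\setminus L_1&\text{contribution}\\ \hline
M_{i,j}\supset M_{i+1,j}& i=0,\ j\leq0&(q-1)t/(1-t)\\
M_{i,j}\supset M_{i,j+1}& j=0,\ i\leq0&(q-1)t/(1-t)\\
M_{i,j}\supset N_{i,j,e}& i=0>j\ \text{ or }\ j=0>i&-2(q-1)t^2/(1-t)\\
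M_{i,j}\supset N_{i,j,e}& i=j=0,\ e\neq1&-(q-2)t\\
N_{i,j,e}\supset M_{i+1,j+1}& i=j=0,\ e=1&-1
\end{array}
\]
The contributions add up to $qt-1$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop_links}]
(1) Take $\varphi=(1-q^{-k})^{-1}\varphi_{-1,\beta}$. Condition (i) follows from \eqref{equation_elliptic}. The polynomials in Lemma \ref{lemma_chains} form an open set, on which
\[
N(f,\widehat\varphi)\doteq(1-q^{-k})(1-q^{1-k}).
\]

(2) Let $U$ be a ball inside that open set, and write $\varphi'=\varphi_{-1,\beta}$ and $U'=U_{-1,\beta}$. The pairs $(X,u)$ in the support of $\widehat\varphi_U$ with $f_X\in U'$ form a compact set. They are all cyclic, since $u\neq0$ and $f_X$ is irreducible. Hence on $U'$ the integral $O(f,\widehat\varphi_U,s)$ is locally constant in $f$ and is a Laurent polynomial in $q^{-s}$.

For every $g$ we have
\[
\int\widehat\varphi_U(g\cdot x)\varphi'(x)\,dx=\int\varphi_U(g\cdot x)\widehat{\varphi'}(x)\,dx .
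\]
Integrate against $|\det g|^sdg$, where $\operatorname{Re}s<1$, and apply \eqref{equation_measure}. This gives
\[
\int O(f,\widehat\varphi_U,s)O(f,\varphi',1-s)\,df=\int O(f,\varphi_U,s)O(f,\widehat{\varphi'},1-s)\,df .
\]
By \eqref{equation_phiU}, \eqref{equation_elliptic} and Lemma \ref{lemma_chains}, both sides are Laurent polynomials in $q^{-s}$. We may therefore put $s=k$. With $df$ giving volume one to $\Z_q^n$, we find
\[
\int_{U'}O(f,\widehat\varphi_U)\,df\doteq1-q^k .
\]
The set $U'$ is a finite disjoint union of balls on which the integrand is constant, and their volumes are powers of $q$. On one of them $\ord O(f,\widehat\varphi_U)\leq\ord(1-q^k)$. So $\varphi=(1-q^{-k})^{-2}\varphi_U$ satisfies (i) and (ii) with $c=0$.

(3) Take $\varphi=(1-q^{-k})^{-1}\varphi_{1,\beta}$, and let $f\in\Z_q[T]$ be irreducible modulo $q$. We sum over chains with $\alpha L_i\subset L_{i-1}$. Since $\alpha$ is a unit, some induced map vanishes, which means that some $L_i$ is stable under $\alpha$. The only stable lattices are the $q^m\cO_E$, so $\nu=1$.

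The chain then corresponds to a flag $(V_i)$ in $\cO_E/q$ with $\alpha V_i\subset V_{i+1}$. Such a flag is determined by the line $V_1$, which is arbitrary. Thus $O(f,\widehat\varphi_{1,\beta})$ is, up to a $p$-adic unit, a sum of $(q^n-1)/(q-1)$ powers of $q$. This sum and the ratio $(1-q^{-nk})/(1-q^{-k})$ are both congruent to $n$ modulo $p$. Hence $\ord N(f,\widehat\varphi)=0$.

(4) Here we take $\psi$ of conductor $\Z_q$. Let $\varphi$ satisfy (i) and (ii), and let $m$ be large. Put $\xi(t)=\psi(q^{-m}t)$ on $q^{-m}+\Z_q$ and $\xi(t)=0$ elsewhere. In degree $n+1$ define
\[
\varphi^+\left(\begin{pmatrix}X&B\\C&t\end{pmatrix},\begin{pmatrix}u\\v\end{pmatrix}\right):=\varphi(X,u)\xi(t)
\]
if $B$ and $C$ are integral and $v\in\Z_q^\times$, and let $\varphi^+$ vanish otherwise. Its transform has the same shape, with $\widehat\varphi$ and $\widehat\xi$. The function $\widehat\xi$ is supported on $-q^{-m}+\Z_q$, where its values are roots of unity. Both $\xi$ and $\widehat\xi$ are invariant under $q^m\Z_q$.

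A matrix in either support has one simple eigenvalue $\lambda$ with $|\lambda|=q^m$, and its other eigenvalues are bounded independently of $m$. Solving for its left and right $\lambda$-eigenvectors, we can write it uniquely as
\[
h\diag(X_1,\lambda)h^{-1},\qquad h=\begin{pmatrix}1&Y\\Z&1\end{pmatrix},\quad Y\equiv0,\ Z\equiv0\pmod{q^m}.
\]
Conversely, for bounded $X_1$ and any such $h$, this product has integral off-diagonal blocks, and its diagonal blocks are congruent to $X_1$ and $\lambda$ modulo $q^m$. Also $h$ moves bounded vectors by a bounded multiple of $q^m$.

Consider the pair $x=(\diag(X_f,\lambda),(e_1,1))$, for which $|\Delta(x)|=|f(\lambda)|=q^{mn}$. By the last paragraph, $\varphi^+(g\cdot x)$ vanishes unless $g=h\diag(g_1,v)$ with $v\in\Z_q^\times$, and then it equals $\varphi(g_1\cdot x_f)\xi(\lambda)$. On this set the Haar measure is a rational multiple of $dY\,dZ\,dg_1\,dv$. Therefore
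\[
O\left((T-\lambda)f,\varphi^+\right)=C_m\,\xi(\lambda)\,O(f,\varphi),
\]
and the orbital integral vanishes at polynomials not of this form. The same formula holds for the transforms, with the same $C_m\in\Q^\times$. Dividing $\varphi^+$ by $C_m(1-q^{-k})$ proves (4).
\end{proof}

\section{Proof of the results}\label{section_proof}
From now on $n$ and $A$ are as in Theorem \ref{theorem_main}. Write
\[
n=mp^b,\quad p\nmid m,\qquad A=\bigoplus_{i=1}^g\Z/p^{a_i},\quad b\geq a_1\geq\cdots\geq a_g\geq1,
\]
and fix a multiple $k>n$ of $(p-1)|A|$. The preceding sections apply with this $k$ in every degree from $2$ to $n$.

Let $\Q_1$ be the subfield of degree $p$ in $\Q_\infty$. Let $r_1,\ldots,r_g$ be distinct primes with $r_i\equiv1\pmod{p^{b+1}}$, each of which is a $p$-th power modulo each of the others. We say that a totally real field $K$ is \emph{of type $A$} with respect to these primes if the following hold.
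\begin{enumerate}
\item[(P)] The extension $K\Q_1/K$ is ramified at some prime above $p$.
\item[(R)] For each $i$ there is a single prime $\fr_i$ of $K$ above $r_i$. Its ramification index is $p^{a_i}$, and $r_i$ is not a $p$-th power in $K_{\fr_i}$.
\end{enumerate}
These conditions depend only on the completions of $K$ at $p,r_1,\ldots,r_g$. The starting field for the proof of Theorem \ref{theorem_main} is supplied by the next result.

\begin{theorem}\label{theorem_tower}
For infinitely many primes $q>n$ there is a totally real field $K$ of degree $n$ that is totally ramified at $q$, is of type $A$ with respect to primes different from $q$, and has $\cT_K\cong A$.
\end{theorem}

We assume this for the moment and deduce Theorem \ref{theorem_main} and its corollaries. Theorem \ref{theorem_tower} is proved in Section \ref{subsection_tower}.

\subsection{Proof of Theorem \ref{theorem_main}}
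Let $H_i$ be the subfield of degree $p^{a_i}$ in $\Q(\mu_{r_i})$, and let $H=H_1\cdots H_g$.

\begin{lemma}\label{lemma_genus}
Let $K$ be of type $A$. Then $KH/K$ is unramified with group $A$, and this group is generated by the Frobenius elements of $\fr_1,\ldots,\fr_g$. There are surjections
\[
\cT_K\longrightarrow\Cl_p(K)\longrightarrow A .
\]
\end{lemma}
\begin{proof}
The extension is unramified by Abhyankar's lemma, and its group is a subgroup of $\Gal(H/\Q)\cong A$. Let $\chi_i$ be a character of $\Gal(H_i/\Q)$ onto $\Z/p$. Over $\Q_{r_i}$ it cuts out $\Q_{r_i}(r_i^{1/p})$. By (R), it is nontrivial on the Frobenius element of $\fr_i$. For $l\neq i$, the character $\chi_l$ is trivial on this element because $r_i$ is a $p$-th power modulo $r_l$. So the Frobenius elements generate $A/pA$, and hence $A$.

By (P), the Hilbert $p$-class field of $K$ meets $K_\infty$ in $K$. This gives the first surjection.
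\end{proof}

\begin{lemma}\label{lemma_zeta}
Let $K$ be a totally real field satisfying \textup{(P)}, and let $k$ be any positive multiple of $p-1$. Put $z(K):=\ord\left(\zeta_K(1-k)/\zeta(1-k)\right)$. Then
\[
\min\{z(K),\ord(pk)\}=\min\{\ord|\cT_K|,\ord(pk)\},
\]
where $\ord|\cT_K|=\infty$ if $\cT_K$ is infinite.
\end{lemma}
\begin{proof}
Condition (P) implies $K\cap\Q_\infty=\Q$. By Deligne and Ribet \cite{DRib}, there is $\Phi_K\in\Z_p[[T]]$ such that
\[
\zeta_K(1-k)\prod_{\fp\mid p}(1-N\fp^{k-1})=\frac{\Phi_K((1+p)^k-1)}{(1+p)^k-1}
\]
for all such $k$. By Colmez's residue formula \cite{Colmez}, $\Phi_K(0)$ has the same valuation as
\[
p\,h_KR_p(\disc K)^{-1/2}\prod_{\fp\mid p}(1-N\fp^{-1}),
\]
where $R_p$ is the $p$-adic regulator. By the formula of Coates \cite[Appendix]{Coates}, this valuation is $\ord|\cT_K|$. Finally, $(1+p)^k-1$ and $\zeta(1-k)^{-1}$ both have valuation $\ord(pk)$, the latter by the von Staudt--Clausen theorem.
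\end{proof}

\begin{proof}[Proof of Theorem \ref{theorem_main}]
Take $q\neq p$ and $K$ from Theorem \ref{theorem_tower}. Since $\ord(pk)>\ord|A|$, Lemma \ref{lemma_zeta} gives $z(K)=\ord|A|$. Tame inertia at $q$ acts on the embeddings of $K$ as an $n$-cycle. By Chebotarev's theorem some prime $\ell_1$ is inert in $K$. Let $S=\{p,r_1,\ldots,r_g,\ell_1\}$.

If $n=2$, we keep $K$. If $n\geq3$, apply Theorem \ref{theorem_change} with Proposition \ref{prop_links}(2). This replaces $K$ by an algebra with completion $E_{n-1}\times\Q_q$ at $q$, where $E_{n-1}$ is totally ramified. It is a field because $\ell_1$ is still inert. Inertia at $q$ now acts as an $(n-1)$-cycle, so some unramified prime $\ell_2$ has such a cycle as its Frobenius element. Add $\ell_2$ to $S$.

Now use Theorem \ref{theorem_change} with parts (2) and (4) of Proposition \ref{prop_links} to change the completion at $q$ along
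\[
E_{n-1}\times\Q_q\xrightarrow{\ 0\ }E_{n-2}\times\Q_q^2\xrightarrow{\ 0\ }\cdots\xrightarrow{\ 0\ }E_2\times\Q_q^{n-2},
\]
where $E_j$ is totally ramified of degree $j$. Call the resulting field $K'$, and put $K'=K$ if $n=2$. Its Galois group is transitive and contains an $(n-1)$-cycle, so it is doubly transitive. Inertia at $q$ supplies a transposition. Hence $K'$ is an $S_n$-field.

The completions at $p,r_1,\ldots,r_g$ have not changed, so $K'$ is of type $A$. No step has increased $z$, so $z(K')\leq\ord|A|$. Lemma \ref{lemma_zeta} gives $|\cT_{K'}|\leq|A|$. Both surjections in Lemma \ref{lemma_genus} are therefore isomorphisms, and $K'H$ is the Hilbert $p$-class field of $K'$. Since $K'$ is ramified at $q$ and $q$ can be arbitrarily large, we obtain infinitely many fields.
\end{proof}

\subsection{Proof of Corollaries \ref{coro_rank} and \ref{coro_zeta}}
Apply Theorem \ref{theorem_main} with $A=(\Z/p)^g$. This proves Corollary \ref{coro_rank}. The fields constructed above satisfy (P) and have $\ord|\cT_K|=g$. If $(p-1)p^g$ divides $k$, then $\ord(pk)>g$, and Lemma \ref{lemma_zeta} gives Corollary \ref{coro_zeta}.

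\subsection{Proof of Theorem \ref{theorem_tower}}\label{subsection_tower}
We begin with the part of the degree that is prime to $p$.

\begin{lemma}\label{lemma_base}
For infinitely many primes $q\equiv1+p\pmod{p^2}$ there is a totally real field $K_0$ of degree $m$, totally ramified at $q$, in which $p$ splits completely and for which $\cT_{K_0}=0$.
\end{lemma}
\begin{proof}
If $m=1$, take $K_0=\Q$. Otherwise choose a prime $q_1>n$ that is a primitive root modulo $p^2$. Then
\[
\ord\left((q_1^k-1)(q_1^{k-1}-1)\right)=\ord(pk)=-\ord\zeta(1-k).
\]
Put $F_1=\Q$. For $2\leq j\leq m$, apply Theorem \ref{theorem_change} and Proposition \ref{prop_links}(1) to $F_{j-1}\times\Q$, at the prime $q_1$ and with $S=\{p\}$. We obtain a totally real field $F_j$ of degree $j$, totally ramified at $q_1$ and split at $p$, with
\[
\ord\zeta_{F_j}(1-k)\leq\ord\zeta_{F_{j-1}}(1-k).
\]
Thus $z(F_m)\leq0$.

The Galois group of $F_m$ contains an $m$-cycle. Its Galois closure is unramified at $p$, and so it is linearly disjoint from $\Q(\mu_{p^2})$. Hence infinitely many primes $q>n$ with $q\equiv1+p\pmod{p^2}$ are inert in $F_m$. At such a prime apply Theorem \ref{theorem_change} and Proposition \ref{prop_links}(3), again with $S=\{p\}$. The resulting field $K_0$ has $z(K_0)\leq0$, so $\cT_{K_0}=0$ by Lemma \ref{lemma_zeta}.
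\end{proof}

Fix such a prime $q>n$. We build $K$ from $K_0$ by $b$ cyclic extensions of degree $p$. The prime $q$ is primitive in the sense of the theory of $p$-rational fields, and the last step below adapts the genus argument of that theory (see \cite[Chapter IV]{Gras}).

For $0\leq j\leq b$ put
\[
A_j:=p^{b-j}A\cong\bigoplus_{i=1}^{g_j}\Z/p^{a_i+j-b},
\]
where $g_j$ is the number of $i$ with $a_i+j>b$. Then $A_0=0$, $A_b=A$ and $|A_{j+1}|=p^{g_{j+1}}|A_j|$. We construct totally real fields $K_j$ of degree $mp^j$, and primes $r_1,\ldots,r_{g_j}$ that are primitive roots modulo $q$, such that
\begin{equation}\label{equation_induction}
K_j\text{ is totally ramified at }q,\qquad K_j\text{ is of type }A_j,\qquad\cT_{K_j}\cong A_j .
\end{equation}
Lemma \ref{lemma_base} is the case $j=0$, and Theorem \ref{theorem_tower} is the case $j=b$. Suppose that $K=K_j$ is given, with $j<b$. Write $s=g_j$ and $s'=g_{j+1}$, and let $\fq$ be the prime of $K$ above $q$. All characters below take values in $\Z/p$ and are written additively.

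\smallskip
\emph{Step 1. There is a character $\chi'$ of $\Gal(\overline{\Q}/K)$ whose ramified primes not above $p$ are exactly $\fq,\fr_1,\ldots,\fr_s$.}

Let $V\subset K^\times/K^{\times p}$ consist of the classes that have all valuations divisible by $p$ and are $p$-th powers at every prime above $p$. Shafarevich's formula \cite[Chapter X, \S7]{NSW} reads
\[
\dim_{\F_p}\Gal(M_K/K)/p=1+\dim V+\#\{\fp\mid p:\mu_p\subset K_\fp\}.
\]
The left side is $1+s$, so $\dim V\leq s$. The primes $r_1,\ldots,r_s$ lie in $V$, by (R) and because $r_i\equiv1\pmod{p^2}$. They are independent, since a rational number that is a $p$-th power in a totally real field is a $p$-th power in $\Q$. So they form a basis of $V$.

At a prime $\mathfrak{l}\nmid p$, an element of $V$ defines a class in $\cO_{\mathfrak{l}}^\times/\cO_{\mathfrak{l}}^{\times p}$. Choose a nontrivial character $\lambda_\fq$ of $\cO_\fq^\times$. Then $\lambda_\fq(r_i)\neq0$, because the residue field is $\F_q$ and $r_i$ is a primitive root. By (R), there is a nontrivial character $\lambda_i$ of $\cO_{\fr_i}^\times$ with $\lambda_i(r_i)=-\lambda_\fq(r_i)$. We also have $\lambda_l(r_i)=0$ for $l\neq i$.

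Thus the character $\lambda_\fq+\sum\lambda_i$ of $\prod_{\mathfrak{l}\nmid p}\cO_{\mathfrak{l}}^\times$ vanishes on the image of $V$. This says that it vanishes on the intersection of this group with $K^\times\mathbb{A}_K^{\times p}$. It therefore extends to a character of the idele class group with values in $\Z/p$, and class field theory gives $\chi'$.

\smallskip
\emph{Step 2. Choice of the new primes.}

Let $L'/K$ be the extension cut out by $\chi'$. It is totally and tamely ramified at $q$ over $\Q$. We choose $r_i$ for $s<i\leq s'$ one at a time. Consider the Galois closure of the field generated by $L'$, $\mu_q$, $\mu_{p^{b+1}}$, and all $\mu_{r_l}$ and $r_l^{1/p}$ with $l<i$. Let $r_i$ be an unramified prime whose Frobenius element generates an inertia group at $q$.

Then $r_i$ is inert in $L'$ and is a primitive root modulo $q$. It also splits in every subfield unramified at $q$. Hence $r_i\equiv1\pmod{p^{b+1}}$, and for $l<i$ each of $r_i$ and $r_l$ is a $p$-th power modulo the other. Put $\fr_i=r_i\cO_K$.

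\smallskip
\emph{Step 3. The field $K_{j+1}$ and its type.}

Let $\chi_0$ cut out $\Q_1$, and let $\chi_i$ be a nontrivial character of conductor $r_i$. Restrict them to $K$, and put
\[
\chi:=\chi'+\sum_{s<i\leq s'}\chi_i+t\chi_0 .
\]
We choose $t\in\Z/p$ as follows. By (P), $\chi_0$ is nontrivial on the inertia group $I_\fp$ of some $\fp\mid p$. If $\chi'|_{I_\fp}$ is a multiple of $\chi_0|_{I_\fp}$, choose $t$ so that $\chi|_{I_\fp}=0$. Otherwise take $t=0$. In both cases $\chi_0$ is nontrivial on $I_\fp\cap\ker\chi$.

Let $L=K_{j+1}$ be the extension cut out by $\chi$. It is totally real and satisfies (P). Away from $p$, it is ramified over $K$ exactly at $\fq,\fr_1,\ldots,\fr_{s'}$. So $L$ is totally ramified at $q$, and it has a single prime above each $r_i$, with the ramification index required for $A_{j+1}$.

As in the proof of Lemma \ref{lemma_genus}, the last condition in (R) says that $\chi_i$ is nontrivial over the completion of $L$ at $r_i$. For $i\leq s$, the character $\chi_i$ is nontrivial and unramified over $K_{\fr_i}$, and it remains nontrivial in a totally ramified extension. For $i>s$, we have $\chi=\chi'+\chi_i$ over $K_{\fr_i}$, so $\chi_i=-\chi'$ over the completion of $L$. By Step 2, $\chi'$ is nontrivial and unramified over $K_{\fr_i}$, and the same argument applies. Hence $L$ is of type $A_{j+1}$.

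\smallskip
\emph{Step 4. We have $\cT_L\cong A_{j+1}$.}

Put $\Gamma=\Gal(L/K)$ and $\mathfrak{X}=\Gal(M_L/L)$. Let $L^*$ be the largest subfield of $M_L$ that is abelian over $K$. Since $\Gamma$ is cyclic, $\Gal(L^*/L)$ is the group of coinvariants $\mathfrak{X}_\Gamma$.

In $\Gal(L^*/K)$ the inertia groups at $\fq,\fr_1,\ldots,\fr_{s'}$ have order $p$, and their common fixed field lies in $M_K$. Therefore
\[
[L^*:K_\infty]\leq p^{s'+1}|A_j|=p|A_{j+1}| .
\]
Let $H$ be the abelian field of Lemma \ref{lemma_genus} for the group $A_{j+1}$. Then $L^*$ contains $L_\infty H$. By (P) we have $LH\cap L_\infty=L$, so $[L_\infty H:K_\infty]=p|A_{j+1}|$. It follows that $L^*=L_\infty H$, and
\[
\mathfrak{X}_\Gamma=\Gal(L_\infty/L)\times\Gal(LH/L)\cong\Z_p\times A_{j+1}.
\]

Consider the Frobenius elements in $\mathfrak{X}$ of the primes of $L$ above $q,r_1,\ldots,r_{s'}$. The one above $q$ generates $\Gal(L_\infty/L)$, because its norm is $q\equiv1+p\pmod{p^2}$. The others are trivial in $\Gal(L\Q_1/L)$, and by Lemma \ref{lemma_genus} they generate $\Gal(LH/L)$. So together they generate $\mathfrak{X}_\Gamma$. By Nakayama's lemma they generate $\mathfrak{X}$ over $\Z_p[\Gamma]$.

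Each of these primes is ramified in $L/K$, so its Frobenius element is fixed by $\Gamma$. Hence $\Gamma$ acts trivially on $\mathfrak{X}$. Thus $M_L=L^*$ and $\cT_L\cong A_{j+1}$. This proves \eqref{equation_induction} for $j+1$ and completes the proof of Theorem \ref{theorem_tower}. \qed

\end{document}
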